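\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\R}{\mathfrak R}
\newcommand{\bM}{\mathbf M}\newcommand{\Bp}{\mathbf B_+}
\newcommand{\ep}{\varepsilon}\newcommand{\la}{\lambda}
\newcommand{\down}[1]{\lfloor #1\rfloor}\newcommand{\up}[1]{\lceil #1\rceil}
\newcommand{\pos}[1]{\langle #1\rangle}
\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\den}{den}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\dlog}{dlog}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
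\newtheorem{remark}[subsection]{Remark}

\title[A doubly exponential bound for complements]
{A doubly exponential bound in the second main theorem on complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the index of complements on Fano type varieties is at most
doubly exponential in the dimension and polynomial in the denominator of the
boundary. Both orders of growth are optimal.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper gives a quantitative form of the second main theorem on
complements. For a finite set $\R\subset[0,1]\cap\QQ$ put
$\Phi(\R)=\{1-r/m\mid r\in\R,\ m\in\ZZ_{>0}\}$. Prokhorov and Shokurov
\cite[Th.~1.4]{PS09} proved that a $d$-dimensional klt log semi-Fano variety of
Fano type (FT) with multiplicities in $\Phi(\R)$ has an $n$-complement for some
$n=n(d,\R)$. They assumed the LMMP, the Borisov--Alexeev conjecture and
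effective adjunction. Birkar \cite[Th.~1.7, 1.8]{Bir} proved this
unconditionally, also for lc pairs and in the relative case. Later results
allow more general multiplicities \cite{HLS}, \cite{Sho20}, or produce klt
complements \cite{OAI}.

These theorems state that a bound exists. The proofs in \cite{PS09} and
\cite{Bir} use Noetherian induction and give no estimate. As far as we know,
estimates were available only in low dimension (see \cite{Sho00}) or under
extra hypotheses, such as coregularity at most one \cite{FFMP}. We prove the
following.

\begin{theorem}\label{main}
There is an absolute, effectively computable constant $C$ with the following
property. Let $I$ be a positive integer with $I\R\subset\ZZ$. Let $X\to Z$ be
a contraction, $z\in Z$ a closed point, and $(X,B)$ an lc pair of dimension
$d$. Assume that $X$ is FT over $Z$, that $B\in\Phi(\R)$, and that $-(K_X+B)$
is nef over $Z$. Then there is a multiple $n$ of $I$ with
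\[
n\le (2I)^{C^d}
\]
and, over a neighbourhood of $z$, a boundary $B^+\ge B$ such that $(X,B^+)$ is
lc and $n(K_X+B^+)\sim0$.
\end{theorem}

We call such a $B^+$ a \emph{monotonic} $n$-complement. It is an
$nk$-complement for every $k\ge1$. So the least common multiple of the
integers up to $(2I)^{C^d}$ is an explicit value for $n(d,\R)$.

\begin{corollary}\label{cor-zero}
Let $Z$ be a point. If $K_X+B\equiv0$, then $n(K_X+B)\sim0$ for some
$n\le(2I)^{C^d}$. If $B=0$, then $|-nK_X|\ne\emptyset$ for some $n\le2^{C^d}$.
\end{corollary}

A doubly exponential bound is needed already for klt Fano varieties without
boundary \cite[Th.~5.1]{TW}. With boundary the order of growth is as follows.

\begin{corollary}\label{cor-sharp}
Let $N(d,I)$ be the least number such that every pair as in Theorem~\ref{main},
with $\R=[0,1]\cap\frac1I\ZZ$, has an $n$-complement with $I\mid n$ and
$n\le N(d,I)$. Then
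\[
2^{d-1}\le\frac{\log N(d,I)}{\log 2I}\le C^d\qquad(d,I\ge1).
\]
\end{corollary}

\begin{remark}
We do not determine $N(d,I)$ itself, and we have not optimized $C$. The
examples suggest that $C^d$ can be replaced by a constant times $2^d$. Our
argument does not prove this.
\end{remark}

The proof uses neither boundedness of Fano varieties nor ACC theorems.
Section~\ref{s-red} reduces it to an exceptional case. There, instead of
bounding the variety, we bound a Seshadri constant from below
(Theorem~\ref{sesh}). For this we study the successive minima of the
projective cone over $X$. A large gap between two minima gives a fibration of
the cone. Either its fibres are transversal to the rulings, and then they are
of log general type and induction bounds the gap; or they are unions of
rulings, and then an integrality argument applies.

The moduli part of adjunction causes a second difficulty. Its Cartier index
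is the least common multiple of local denominators, and using it would add an
exponential at every step. We therefore work with generalized pairs for which
only the local denominators are bounded (Section~\ref{s-hyp}).

The general scheme in Sections~\ref{s-red}, \ref{s-gap} and~\ref{s-zero}
follows \cite{PS01}, \cite{PS09}, \cite{HMX} and \cite{Bir}. Successive minima
of divisors are due to Ambro and Ito \cite{AI}, building on \cite{EKL} and
\cite{Nak}. That a small Seshadri constant forces a fibration goes back to
Nakamaye \cite{Nak} and Hwang and Keum \cite{HK}. Gaps on an auxiliary bundle
have also been combined with subadjunction in recent work on non-vanishing;
see the survey \cite{Jet}.

\section{Preliminaries}
\subsection{Notation}
We work over $\CC$. Theorem~\ref{main} then holds over any algebraically closed
field of characteristic zero by the Lefschetz principle. Divisors have rational
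coefficients unless stated otherwise, and $\den(x)$ is the denominator of
$x\in\QQ$. We identify a $\QQ$-Cartier divisor with its pull-backs, so that
$\mult_ED$ makes sense for every prime divisor $E$ over $X$.

On an FT variety we may run the MMP for any divisor, and nef divisors are
semiample \cite{BCHM}. The FT property is preserved by contractions, by flips,
and by extracting divisors of log discrepancy $<1$ with respect to a
complement \cite[Lemma~2.8]{PS09}.

\subsection{Pairs}
A \emph{pair} $(X,B,\bM)$ is a generalized pair \cite{BZ}. Thus $X$ is normal
and projective over a base $Z$, which is a point unless stated otherwise, $B$
is a boundary, $\bM$ is a b-divisor that descends to a relatively nef
$\QQ$-Cartier divisor on some model, and the \emph{log divisor}
\[
P:=K_X+B+\bM_X
\]
is $\QQ$-Cartier. We write $a(E)$ for the log discrepancy of $E$. Then
\begin{equation}\label{cong}
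\mult_EP+a(E)\equiv\mult_E\bM\pmod\ZZ .
\end{equation}
A \emph{$\QQ$-complement} is an lc pair $(X,B+G,\bM)$ with $0\le G\sim_\QQ-P$.
A \emph{log smooth model} of an lc pair is a log resolution on which $\bM$
descends, with the strict transform of $B$ plus the reduced exceptional divisor
as boundary. Passing to it adds an effective exceptional divisor to $P$.

\subsection{Volumes}\label{vols}
Let $D$ be a big divisor on a smooth projective $n$-fold $Y$.
\begin{itemize}
\item[(V1)] The positive product $\pos{D^{n-1}}$ is a linear form on $N^1(Y)$,
positive on big classes, and $\pos{D^{n-1}}\cdot D=\vol(D)$. For a prime
divisor $E$, the number $\pos{D^{n-1}}\cdot E$ is the restricted volume
$\vol_{Y|E}(D)$. It is positive if and only if $E\not\subset\Bp(D)$
\cite{BFJ}, \cite{ELMNP}.
\item[(V2)] If $J\ge0$ is supported in $\Bp(D)$, then $J\le N_\sigma(D+J)$
\cite[Th.~A, B]{FKL}.
\end{itemize}

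\subsection{Successive minima}
Let $D$ be a big $\QQ$-Cartier divisor on a normal projective $n$-fold $Y$, and
let $x$ be a very general point. Let $Z_t(x)$ be the intersection of the
supports of all effective $D'\sim_\QQ D$ with $\mult_xD'\ge t$. Put
\[
\la_i(D)=\inf\{t\mid\dim_xZ_t(x)\ge i\},\qquad \la_1\le\dots\le\la_n .
\]
These are the minima of \cite{AI}, in reversed order. They are homogeneous
birational invariants, and they do not decrease when a pseudo-effective divisor
is added to $D$. We use the following facts from \cite{AI} and \cite{EKL}.
\begin{itemize}
\item[(M1)] $\prod\la_i\le\vol(D)\le n!\prod\la_i$.
\item[(M2)] (Differentiation.) If $V\ni x$ is a component of $Z_t(x)$ and
$0\le D'\sim_\QQ D$ has $\mult_xD'\ge t+s$, then $\mult_VD'\ge s$.
\item[(M3)] If $D$ is nef, then $\la_1$ is its Seshadri constant at $x$. In
particular $D^e\cdot V\ge\la_1^e\mult_xV$ for each $e$-dimensional $V\ni x$.
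\item[(M4)] If $Y$ is smooth, then $|K_Y+\up D|$ is nonempty when $\la_1>n$,
and birational when $\la_1>2n$.
\end{itemize}

\begin{lemma}\label{pseff}
If $Y$ is smooth, then $K_Y+\frac{2n}{\la_1(D)}D$ is pseudo-effective.
\end{lemma}
\begin{proof}
Let $t<\la_1(D)$. On a resolution $Y'$, the moving part of $|mD|$ divided by
$m$ is a nef divisor $D'$ with $\la_1(D')\ge t$, for suitable $m$. Suppose that
$K_{Y'}+\frac{2n}tD'$ is not pseudo-effective. Then it is negative on a
covering family of curves \cite{BDPP}. By \cite{MM} a very general point lies
on a rational curve of $D'$-degree $<t$. This contradicts (M3).
\end{proof}

\section{Hyperstandard multiplicities}\label{s-hyp}
\begin{definition}\label{type}
Let $q$ be a positive integer and $N\ge1$ a real number. For a pair and a prime
divisor $E$ over $X$ put $m_E=\den(q\mult_EP)$ and $N_E=\den(q\mult_E\bM)$. The
pair is \emph{of type $(q,N)$} if
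\begin{itemize}
\item[(a)] $N_E\le N$ for every $E$ over $X$, and
\item[(b)] $m_E\,a(E)\le1$ for every $E$ on $X$.
\end{itemize}
Throughout the paper $Q:=2qN$.
\end{definition}

A pair with $\bM=0$ is of type $(I,1)$ exactly when
$B\in\Phi([0,1]\cap\frac1I\ZZ)$.

\subsection{Elementary properties}\label{elem}
By \eqref{cong} we have $qN_Em_Ea(E)\in\ZZ$. Hence the nonzero multiplicities
of $B$ are at least $1/Q$.

Suppose that $\bM$ descends to a smooth model and has simple normal crossing
support there. Monomial valuations show that (a) is then equivalent to the
following: the local Cartier index of $q\bM$ on this model is at most $N$ at
every point. So (a) survives pull-backs, and the type is inherited by general
fibres. The type is also preserved when we
\begin{itemize}
\item raise a multiplicity to $1$, or extract a divisor and give it
multiplicity $1$;
\item lower a multiplicity from $1$ to $1-1/(sN_E)$, $s\in\ZZ_{>0}$;
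\item perform a birational contraction;
\item add to $\bM$ a nef Cartier divisor or $\frac1q$ times a principal
divisor.
\end{itemize}

Let $S$ be a component of $\down B$. Put $q_S=qN_S$. We \emph{normalize} along
$S$ by changing $\bM$ by $\frac1{q_S}$ times a principal divisor, and choosing
$K_X$, so that $\mult_S\bM=\mult_SP=0$. Adjunction then gives
\[
P_S:=P|_S=K_S+B_S+\bM_S .
\]

\begin{lemma}\label{adj}
Let $(X,B,\bM)$ be of type $(q,N)$, with $X$ $\QQ$-factorial and $(X,S)$ plt.
Assume that $(X,S+(1-\delta)(B-S),(1-\delta)\bM)$ is lc for some
$0\le\delta\le Q^{-3}$. Then $B_S$ is a boundary, and the pair on $S$ is of
type $(q_S,N/N_S)$. In particular $Q$ does not change.
\end{lemma}
\begin{proof}
At a point of the strict transform of $S$, the local index of $q\bM$ is a
multiple of $N_S$. This gives (a). From now on denominators are taken with
respect to $q_S$.

Let $T\subset S$ be a prime divisor and $r$ the index of $X$ along $T$. Let
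$E_i\ne S$ run over the prime divisors containing $T$. Put
$k_i=\mult_T(rE_i|_S)\in\ZZ_{>0}$, $b_i=\mult_{E_i}B$, $p_i=\mult_{E_i}P$ and
$m_i=m_{E_i}$. Then
\[
a(T)=\frac{1-x}r,\qquad x=\sum k_ib_i+\mu,\qquad
\mult_TP_S=\frac1r\sum k_ip_i ,
\]
where $\mu\ge0$ is the contribution of $\bM$. By assumption
$x\le1/(1-\delta)<7/6$. Let $m$ be the least common multiple of the $m_i$, so
that $m_T\mid rm$.

Recall that $b_i\ge1-1/m_i$. Let $\kappa$ be the sum of those $k_i$ for which
$m_i\ge2$. If $\kappa=0$, then $m=1$. If $\kappa=1$, then $1-x\le1/m$. If
$\kappa\ge2$, then $x\ge1$. In each case $m(1-x)\le1$, which gives (b).

It remains to exclude $0<x-1\le2\delta$. By \eqref{cong},
\[
1-x+\sum k_ip_i\equiv r\mult_T\bM_S\pmod\ZZ .
\]
So $\den(x)\le qNm$, and therefore $m\ge1/(\delta Q)\ge4$. Thus some $m_i$, say
$m_1$, is at least $3$. Since $x<7/6$, we get $\kappa=k_1=1$ and $m=m_1$. The
number $y=x-b_1=a(E_1)+(x-1)$ satisfies $0<y\le\delta Q+2\delta\le2/Q^2$. On
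the other hand $y\equiv\mult_{E_1}\bM-r\mult_T\bM_S$ modulo $\frac1{q_S}\ZZ$.
Hence $\den(y)\le Q^2/4$, a contradiction.
\end{proof}

\section{General reduction}\label{s-red}
In this section the base $Z$ is arbitrary, and we work near the fibre over
$z\in Z$.

\begin{lemma}[cf. {\cite[\S3]{PS01}}]\label{plt}
Let $(X,B,\bM)$ be lc, with $X$ $\QQ$-factorial and FT over $Z$. Let $G\ge0$
contain an lc centre, and assume that $-P$ and $-P-G$ are nef over $Z$. Then
there are an lc place $S$ with $\mult_SG>0$, a $\QQ$-factorial model $Y\to X$
extracting at most $S$, and a boundary $\Gamma$ on $Y$ such that $(Y,\Gamma)$
is plt, $\down\Gamma=S$ and $-(K_Y+\Gamma)$ is ample over $Z$.
\end{lemma}
\begin{proof}
Let $(X,\Gamma_0)$ be klt log Fano over $Z$. For $0<\eta\ll1$ let $c$ be the lc
threshold of $G$ with respect to $(X,(1-\eta)B+\eta\Gamma_0,(1-\eta)\bM)$. Then
$c=O(\eta)$. So, on a fixed log resolution, the divisors computing $c$ are lc
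places of $(X,B,\bM)$ lying over $G$. The divisor
$-(1-\eta)P-cG-\eta(K_X+\Gamma_0)$ is ample over $Z$. As usual, we use a part of
it to replace $\bM$ by a general boundary and to leave exactly one of these lc
places, $S$. Extract $S$. Since $-(K_Y+S)$ is ample over $X$, a convex
combination of the crepant boundary with $S$ gives $\Gamma$.
\end{proof}

If $S$ lies over $z$, then $S$ is projective and FT, by adjunction for
$(Y,\Gamma)$.

\begin{lemma}[cf. {\cite[Prop.~6.7]{Bir}}]\label{lift}
Let $(Y,B,\bM)$ be lc of type $(q,N)$ with $-P$ nef over $Z$. Let
$S\subset\down B$ lie over $z$, and let $(Y,\Gamma)$ be as in Lemma~\ref{plt}.
Normalize along $S$. Let $2q_S\mid n$, and let $\varphi\in\CC(S)^*$ satisfy
$\dv\varphi\ge nP_S$. Then there is $\psi\in\CC(Y)^*$ with $\psi|_S=\varphi^3$
and $\dv\psi\ge3nP$.

If $\bM=0$ and $(S,B_S+\frac1n\dv\varphi-P_S)$ is lc, then
$(Y,B+\frac1{3n}\dv\psi-P)$ is lc.
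\end{lemma}
\begin{proof}
For $0<\eta\ll1$ the pair $(Y,(1-\eta)B+\eta\Gamma,(1-\eta)\bM)$ is plt. Let
$a_\eta$ be its log discrepancy and $B_\eta$ its crepant sub-boundary on a log
resolution $W$. For $j=1,2$ put $D_j=-jnP-B_\eta$. Then
\[
D_j-K_W=(1-\eta)\bM_W-(jn+1-\eta)P-\eta(K_Y+\Gamma)
\]
is nef and big over $Z$. By Kawamata--Viehweg vanishing, sections of
$(\up{D_j}+S)|_S$ lift to $W$. The multiplicities of $B_\eta-S$ are $<1$, so
$\varphi^j$ is such a section. Let $\psi_j$ be a lift.

For a prime divisor $E\ne S$ on $Y$ put $y_j=\mult_E(\dv\psi_j-jnP)$ and
$m=m_E$. Then $y_j\in\frac1m\ZZ$, $y_j>-a_\eta(E)$ and $y_2\equiv2y_1$ modulo
$\ZZ$. Since $a_\eta(E)\le\min(1,\frac1m+\eta)$, we have $y_j>-1$ and
$y_j\ge-1/m$. If $m\le2$, the $y_j$ are integers, so they are nonnegative. Let
$m\ge3$. If $y_1=-1/m$, then $y_2\ge1-2/m\ge1/m$. If $y_2=-1/m$, then $y_1$ is
neither $0$ nor $-1/m$, so $y_1\ge1/m$. Thus always $y_1+y_2\ge0$, and we take
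$\psi=\psi_1\psi_2$.

For the last claim put $B^+=B+\frac1{3n}\dv\psi-P$. By inversion of adjunction
\cite{Kwk}, $(Y,B^+)$ is lc near $S$. If it is not lc near the fibre, then the
non-klt locus of $(Y,(1-\eta)B^++\eta\Gamma)$ is disconnected near the fibre.
The log divisor of this pair is anti-ample over $Z$, which contradicts the
connectedness theorem \cite[17.4]{Utah}.
\end{proof}

\begin{remark}\label{lift0}
Suppose in addition that $P\sim_\QQ0$ over $Z$, that $\dim Z\le1$, and that
$n_0P_S\sim0$ with $q_S\mid n_0$. Then $6n_0P\sim0$ near the fibre. Indeed, for
$n=2n_0$ the divisor $\dv\psi-3nP$ is effective, numerically trivial over $Z$,
and does not contain $S$.
\end{remark}

\begin{proposition}\label{reduction}
Assume that Theorem~\ref{main} holds in dimension $d-1$ with the bound
$n_{d-1}$ for $\R=[0,1]\cap\frac1I\ZZ$. Let $(X,B)$ be as in the theorem. Then
either $(X,B)$ has a monotonic $n$-complement with $I\mid n$ and
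$n\le6n_{d-1}$, or we may assume the following\textup:
\begin{itemize}
\item[$(*)$] $Z$ is a point, and if $f\colon X\to Z'$ is the contraction
defined by $-(K_X+B)$, then every lc centre of every $\QQ$-complement of
$(X,B)$ dominates $Z'$.
\end{itemize}
\end{proposition}
\begin{proof}
We may assume that $X$ is $\QQ$-factorial. Given an lc place $S$ of a
$\QQ$-complement, we can \emph{raise} it: extract $S$, give it multiplicity
$1$, and run a $-(K+B)$-MMP over $Z$. The new pair satisfies the hypotheses of
the theorem and has $S$ as an lc place. By the negativity lemma, a monotonic
$n$-complement of the new pair gives one of the old pair.

Let $\dim Z>0$. Adding pull-backs of general divisors through $z$ to a
$\QQ$-complement, we find an lc place over $z$. Raise it, and apply
Lemma~\ref{plt} to the pull-back $G$ of a general divisor through $z$. We get
an lc place $S$ over $z$. By Lemma~\ref{adj} and the assumption, $(S,B_S)$ has a
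monotonic $n$-complement with $I\mid n$, $n\le n_{d-1}$. It is also a
$2n$-complement, and Lemma~\ref{lift} gives a monotonic $6n$-complement.

Let $Z$ be a point. If an lc centre of $(X,B)$ does not dominate $Z'$, we argue
in the same way, with $G$ a small multiple of the pull-back of an ample divisor
containing its image. In general, if $(*)$ fails, raise an lc place that does
not dominate $Z'$. This can only shrink the linear systems $|-m(K+B)|$. So
either $\dim Z'$ drops, or $\CC(Z')$ is unchanged and we are in the case just
treated. The process stops after at most $d+1$ steps.
\end{proof}

\section{Gaps between successive minima}\label{s-fib}
In this section $Y$ is a normal projective $n$-fold, $H$ is a nef and big
$\QQ$-Cartier divisor on $Y$, and $\la_i=\la_i(H)$.

\begin{lemma}\label{fib}
Assume that $\la_{k+1}>4\la_k$. Then there is a rational map
$Y\dashrightarrow Z$ with irreducible $k$-dimensional general fibres,
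equivariant for any $\Gm$-action preserving $H$, such that the closure $F$ of a
very general fibre has the following properties.
\begin{enumerate}
\item[(i)] $F$ is a component of the intersection of all effective
$D\sim_\QQ H$ with $\mult_FD\ge\la_{k+1}/2$.
\item[(ii)] $H^k\cdot F\le2^nn!\,\la_1\cdots\la_k$,\quad
$\la_1(H|_F)\ge\la_1$,\quad $\la_k(H|_F)\le2^nn!\,\la_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\la_k<t<\la_{k+1}/4$. Let $F\ni x$ be a $k$-dimensional component of
$Z_t(x)$. It is also a component of $Z_s(x)$ for $t\le s<\la_{k+1}$. Let
$y\in F$ be very general. By (M2), a divisor of multiplicity $\ge2t$ at $x$ has
multiplicity $\ge t$ at $y$. Hence $Z_t(y)\subset Z_{2t}(x)$, and $Z_t(y)$
coincides with $F$ near $y$. The sets $Z_t(y)$ form an algebraic family for
very general $y$. So $y\mapsto[F]$ is a rational map to the Chow variety with
general fibre $F$. It is canonical, hence equivariant.

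For $i>k$, divisors with $\mult_x\ge\frac34\la_i$ have $\mult_F\ge\la_i/2$ by
(M2), and their base locus has dimension $<i$ at $x$. For $i=k+1$ this gives
(i). Choose general such divisors $D_n,\dots,D_{k+1}$. Then $F$ is a component
of their intersection. As $H$ is nef,
\[
H^n\ge H^k\cdot F\cdot\prod_{i>k}(\la_i/2).
\]
Now (M1) bounds $H^k\cdot F$. Restricting divisors to $F$ shows that
$\la_i(H|_F)\ge\la_i$ for $i\le k$. Then (M1) on $F$ gives the last inequality.
\end{proof}

Note that (ii) also holds for $k=n$ and $F=Y$.

Let $F'\to F$ be a resolution of a general $k$-dimensional fibre. We write
$D\preceq D'$ if $D'+J-D$ is pseudo-effective for some $J\ge0$ whose components
are contracted by $F'\to Y$. If $D$ is big and $D\preceq sH$, then
\[
\la_i(D)\le s\la_i(H|_F),\quad \vol(D)\le s^kH^k\cdot F,\quad
\pos{D^{k-1}}\cdot H\le s^{k-1}H^k\cdot F .
\]

\begin{lemma}[cf. {\cite[Th.~4.2]{HMX}}]\label{sub}
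Let $(Y,B,\bM)$ be a $\QQ$-factorial lc pair of type $(q,N)$. Let $F$ be the
closure of a very general fibre of a rational map. Assume that $F$ is a
component of the intersection of all effective $D\sim_\QQ H$ with
$\mult_FD\ge t$. Let $Y'$ be a log resolution on which $\bM$ descends and the
map is a morphism, and let $F'\subset Y'$ be the fibre corresponding to $F$.

Call a prime divisor $E$ on $Y'$ \emph{bad} if $m_Ea(E)>1$. Let $\Theta$ be the
restriction to $F'$ of the boundary with multiplicity $1$ at bad divisors and
$1-a(E)$ at all others. Then $(F',\Theta,\bM|_{F'})$ is log smooth of type
$(q,N)$, its log divisor is $P|_{F'}+\sum_{\mathrm{bad}}a(E)E|_{F'}$, and
\[
\sum_{\mathrm{bad}}a(E)E|_{F'}\preceq\frac{2nQ}t\,H .
\]
The same holds for $F=Y$ and $t=\infty$.
\end{lemma}
\begin{proof}
Only the last inequality needs proof. It is trivial for $F=Y$, since bad
divisors are exceptional. By tie-breaking there is an effective
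$\Gamma\sim_\QQ\gamma H$, $\gamma\le2n/t$, such that $(Y,\Gamma)$ is lc at the
generic point of $F$ with a unique lc place there, whose centre is $F$.

We use subadjunction \cite{Kaw}, \cite[Th.~1.2]{FH}. On an lc centre of a pair
with effective boundary, the log divisor restricts to $K$ plus a discriminant
b-divisor plus a nef moduli b-divisor. The discriminant is defined by lc
thresholds, and its trace on the normalization of the centre is effective. Let
$\Delta$ and $G$ be the traces on $F'$ of the discriminants of $(Y,B+\Gamma)$
and of $(Y',\Gamma)$. Then $G\ge0$. Since $K_{Y'}|_{F'}=K_{F'}$, the divisor
$\gamma H|_{F'}-G$ is pseudo-effective. For a component $T$ of $E\cap F'$,
\[
1-\mult_T\Delta=a(E,Y,B)-\mult_TG\ge a(E)-\mult_TG .
\]

Assume that $T$ is not contracted in $Y$. Near the generic point of its image,
take the index one cover of $qP$, that is, the minimal cyclic cover on which
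$qP$ becomes principal. It ramifies to order $m_D$ along a prime divisor $D$.
So the crepant pull-back of $B+\Gamma$ is effective, by
Definition~\ref{type}(b). The cover is \'etale over the generic point of $F$.
Its ramification index $e$ over $T$ is divisible by $m_E$, because $qP$ becomes
principal. By the base change formula for discriminants \cite[Th.~3.2]{Amb},
the discriminant upstairs has multiplicity $1-e(1-\mult_T\Delta)$. This number
is nonnegative. Hence $1-\mult_T\Delta\le1/m_E$, and so
$\mult_TG\ge a(E)-1/m_E$.

If $E$ is bad, then $m_Ea(E)\ge1+1/(qN)$ by \ref{elem}. Therefore
$a(E)\le(qN+1)\mult_TG\le Q\mult_TG$.
\end{proof}

\section{Seshadri constants of log divisors}\label{s-sesh}
\begin{theorem}\label{sesh}
There are absolute constants $A$ and $A_1$ with the following property. Let
$(X,B,\bM)$ be a projective lc pair of type $(q,N)$ and dimension $d\ge1$.
\begin{enumerate}
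\item[(i)] If $P$ is big, then $\la_1(P)\ge Q^{-A^d}$.
\item[(ii)] If $-P$ is nef and big, and $a(E)\ge\ep$ for all $E$ over $X$,
where $0<\ep\le1$, then $\la_1(-P)\ge\ep^2Q^{-A_1^d}$.
\end{enumerate}
\end{theorem}

We prove (i) by induction on $d$, and then (ii). Put $u_0=1$ and
$u_j=Q^{-A^j}$ for $j\ge1$. We write $x\lesssim y$ if $x\le Q^{cd^c}y$ for an
absolute constant $c$ that \emph{does not depend on $A$}.

\begin{lemma}\label{curve}
If $d=1$ and $\deg P>0$, then $\deg P\ge Q^{-c}$ for an absolute constant $c$.
\end{lemma}
\begin{proof}
We may assume that $\deg P<1$. Then at most five points $E_i$ have
$m_i:=m_{E_i}\ge2$. For a subset $J$ of these points put
$D_J=q\prod_{i\in J}N_{E_i}\prod_{i\notin J}m_i$. By \eqref{cong}, the positive
number $\deg P+\sum_{i\in J}a(E_i)$ lies in $\frac1{D_J}\ZZ$. So either
$\deg P\ge1/(6D_J)$, or $m_i\le1/a(E_i)\le6D_J$ for some $i\in J$. In the second
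case $D_{J\setminus\{i\}}\le6D_J^2$. We start with the whole set, for which
$D_J\le qN^5$, and finish after at most five steps.
\end{proof}

\begin{lemma}\label{reduced}
Let $(Y,\Theta,\bM)$ be log smooth of type $(q,N)$ and dimension $k\le d+1$,
with big log divisor $P$. Assume Theorem~\ref{sesh}\textup{(i)} in dimension
$k-1$ if $k\ge2$.
\begin{enumerate}
\item[(i)] If $E$ is a component of $\down\Theta$ and $E\not\subset\Bp(P)$, then
$\pos{P^{k-1}}\cdot E\ge u_{k-1}^{k-1}$.
\item[(ii)] If $\down\Theta$ is big, then $\la_k(P)\gtrsim u_{k-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $k=1$, (i) is trivial and (ii) is Lemma~\ref{curve}. Let $k\ge2$.

(i) Lower the other multiplicities equal to $1$ slightly, as in \ref{elem}. The
pair becomes plt, $E$ stays outside $\Bp(P)$, and $\vol_{Y|E}(P)$ does not
increase. Now $P$ is $\QQ$-linearly equivalent to an ample divisor plus an
effective divisor not containing $E$. So by \cite{BCHM} the pair has a
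$\QQ$-factorial plt minimal model on which $E$ survives. There the restricted
volume equals $(P|_E)^{k-1}>0$. Apply Lemma~\ref{adj}, the assumption and (M1).

(ii) By (V1) some component $E$ of $\down\Theta$ is not in $\Bp(P)$. The divisor
$P-K_Y-E$ is pseudo-effective. By Lemma~\ref{pseff}, so is
$(1+2k/\la_1)P-E$, where $\la_i=\la_i(P)$. Hence
\[
k!\,\la_1\la_k^{k-1}\ge\vol(P)=\pos{P^{k-1}}\cdot P
\ge\frac{\la_1}{\la_1+2k}\,u_{k-1}^{k-1}.
\]
If $\la_1\le1$ this gives the claim. If $\la_1>1$ the claim is trivial.
\end{proof}

The next lemma does not use the inductive hypothesis. This is what keeps the
final exponent of the form $A^d$.

\begin{lemma}\label{units}
Let $(Y,\Theta,\bM)$ be log smooth of type $(q,N)$ and dimension $e\le d$, with
big log divisor $P$. If $\CC(Y)$ is generated by units on
$Y\setminus\down\Theta$, then $\vol(P)\gtrsim1$.
\end{lemma}
\begin{proof}
We pass freely to higher log smooth models. Wedge products of $\dlog$'s of
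units show that $K_Y+\down\Theta$ is effective. So $P-\{\Theta\}$ is
pseudo-effective. By \ref{elem}, rounding $\Theta$ up multiplies the volume by
at most $(1+Q)^e$. Thus we may assume that $\Theta$ is reduced.

It suffices to find a surjection $g\colon Y\to\PP^1$, with fibre $Y_0$, such
that $P-cY_0$ is pseudo-effective for some $c\gtrsim1$. Indeed, for an lc pair
$(Y,\Delta)$ and divisible $m$, the bundle $g_*\mathcal O(m(K_{Y/\PP^1}+\Delta))$
is nef \cite[Th.~1.1]{Fuj}. Approximating $\bM$ by general ample boundaries, we
get
\[
(1+3/c)^e\vol(P)\ge\vol(P+3Y_0)\ge\vol(P|_{Y_0}).
\]
A component of a general fibre satisfies the hypotheses of the lemma, so
induction on $e$ finishes the proof.

If $h^0(K_Y+\Theta)\ge2$, we can take $c=1$. Assume that $h^0(K_Y+\Theta)=1$.
Let $T$ be the torus whose characters are the units on $Y\setminus\Theta$
modulo constants. The image of $Y\setminus\Theta$ in $T$ has constant
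logarithmic Gauss map, so it is dense in a coset of a subtorus. No nontrivial
character is constant on it. Hence $Y$ is birational to $T$, and we may assume
that $Y$ dominates a smooth toric compactification of $T$. Put
$\Omega=\dlog x_1\wedge\dots\wedge\dlog x_e$, and let $\xi_1,\dots,\xi_e$ be the
dual invariant vector fields.

No divisor $\{h=0\}$ of $T$ is a component of $\Theta$. Otherwise choose
coordinates with $\xi_1h/h$ nonconstant. The form
$\dlog h\wedge\dlog x_2\wedge\dots\wedge\dlog x_e$ has zero residue along
exceptional divisors centred in $T$. So it is a second section of $K_Y+\Theta$,
a contradiction. Therefore $q\bM$ is integral along the divisors of $T$, and we
may assume that $\bM$ has multiplicity zero along them. Take $K_Y=\dv\Omega$.
Then $P=R+\bM_Y$, where $R=\dv\Omega+\Theta\ge0$.

Put $a_0(E)=1+\mult_E\dv\Omega$. Each $\xi_i$ lowers the order of a function
along $E$ by at most $a_0(E)$. If $E\subset Y$ is not a divisor of $T$, then
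$\mult_ER\ge a_0(E)/2$, since either $E\subset\Theta$ or $a_0(E)\ge2$. Sections
of $mP$ are Laurent polynomials, and a polynomial of degree $\ell$ in the
$\xi_i$ maps them to sections of $mP+2\ell R$.

Let $\square$ be the closure of the union of the Newton polytopes of sections
of $mP$, scaled by $1/m$. Let $v$ be a primitive one-parameter subgroup of $T$,
and $C_v$ the closure of a general orbit. Outside $T$ it meets only the two
toric divisors $E_{\pm v}$. Hence
\[
0<P\cdot C_v=\bM_Y\cdot C_v=\mult_{E_v}\bM+\mult_{E_{-v}}\bM ,
\]
and this number is at least $1/(qN^2)$. For small $\eta>0$, the divisor $P$ is
$\QQ$-linearly equivalent to $(1-\eta)\bM_Y$ plus an ample plus an effective
divisor. Restricting sections to $C_v$, we see that the width of $\square$ with
respect to $v$ is at least $\bM_Y\cdot C_v\ge1/(qN^2)$.

Let $w$ be the largest number such that $wu\in\square-\square$ for a nonzero
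lattice vector $u$. By Mahler's transference theorem \cite[Ch.~VIII]{Cas},
$\square$ has width at most $e!\,w$ with respect to $e$ independent
one-parameter subgroups. In particular $e!\,w\ge1/(qN^2)$. Moreover, by Lagrange
interpolation in these $e$ directions, each monomial of a section of $mP$ can be
isolated by a polynomial in the $\xi_i$ of degree at most $e\,e!\,mw$. So
$P+2e\,e!\,wR+\dv x^p\ge0$ for all $p\in\square$. Apply this to the two ends of
a segment $wu$ in $\square$. We find that $P+2e\,e!\,wR-wY_0$ is
pseudo-effective, where $Y_0$ is a fibre of $g=x^u$. Since $P-R$ is nef, we can
take $c=w/(1+2e\,e!\,w)\gtrsim1$.
\end{proof}

\subsection{The cone}
In case (i) we pass to a log smooth model, lower the multiplicities equal to
$1$, and run the MMP \cite[Lemma~4.4]{BZ}. So we may assume that the pair is
$\QQ$-factorial and klt and that $L:=qP$ is nef and big. In case (ii) we take a
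small $\QQ$-factorialization and put $L:=-qP$. Let
\[
\pi\colon Y=\operatorname{Proj}_X\bigoplus_{m\ge0}\ \bigoplus_{0\le j\le m}
\mathcal O_X(\down{jL})\,z^j\longrightarrow X .
\]
The variety $Y$ is $\QQ$-factorial of dimension $d+1$, and $\Gm$ acts on it by
scaling $z$. It has two disjoint fixed sections $H_0$ and $H$, with
$H-H_0=L-\dv z$. The divisor $H$ is nef and big, and
$H^{e+1}\cdot\pi^{-1}(W)=L^e\cdot W$ for a general $e$-dimensional $W\subset X$.
The fibre over a prime divisor $E$ has multiplicity $m_E$, and
\[
K_Y+H_0+H=\pi^*\Bigl(K_X+\sum(1-1/m_E)E\Bigr).
\]
So $\pi^*P$ is the log divisor of an lc pair of type $(q,N)$ on $Y$. An
invariant divisor over $Y$, other than $H_0$ and $H$, has the same log
discrepancy as the restriction of its valuation to $\CC(X)$.

Put $\la_i=\la_i(H)$, $\la=\la_1$ and $\la_{d+2}=\infty$. Applying (M3) to the
preimages of curves gives
\begin{equation}\label{square}
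\la_1(L)\ge\la^2 .
\end{equation}
So we must bound $\la$ from below, and we may assume that $\la\le1$.

\subsection{The first large gap}
For $1\le j\le d$ put $\rho_j=Q^{c_1d^{c_1}}/u_{j-1}$, where the absolute
constant $c_1\ge2$ is fixed in \ref{transv}. Put
\[
V=\prod_{j=1}^d\rho_j^{\,d+1-j}.
\]
Let $k$ be the least index with $\la_{k+1}>\rho_k\la_k$. If there is none, let
$k=d+1$. Let $F$ be the fibre given by Lemma~\ref{fib}, or $F=Y$ if $k=d+1$.
Then
\begin{equation}\label{degF}
\la_k\le\la V,\qquad H^k\cdot F\lesssim\la^kV .
\end{equation}

Apply Lemma~\ref{sub} with an equivariant resolution, and then raise all
components of $(H_0+H)|_{F'}$ to multiplicity $1$. If $E$ is such a component
and is not bad, then $\mult_E(H_0+H)=|\mult_E(L-\dv z)|\ge1/m_E\ge a(E)$. So the
raising adds at most $H_0+H\preceq2H$. We obtain a log smooth pair
$(F',\Theta,\bM)$ of type $(q,N)$ with log divisor
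\begin{equation}\label{PF}
P_F=P|_{F'}+\sum_{E\subset\down\Theta}a(E)E\preceq t_1H,\qquad
t_1\lesssim\max(1,1/\la_{k+1}).
\end{equation}
Put $t=3k/\la$. By (M4) the system $|K_{F'}+\up{tH}|$ is birational. Let $H'$ be
its moving part on a higher log smooth model, where \eqref{PF} still holds.
Since $\up{tH}-tH\le\Theta$,
\begin{equation}\label{Hprime}
H'\preceq t_2H,\qquad t_2\lesssim1/\la,\qquad H'^k\lesssim V .
\end{equation}

The fibration is equivariant. So either $F$ is \emph{stable} under $\Gm$, or it
is \emph{transversal}: $\pi|_F$ is generically finite, and then $L|_F$ is big.

\subsection{Transversal fibres}\label{transv}
Suppose that $F$ is transversal, so that $k\le d$, and that $P_F$ is big. The
divisor $\down\Theta$ is big, as it supports $H|_{F'}$. Lemma~\ref{reduced}(ii),
\eqref{PF} and Lemma~\ref{fib}(ii) give
\[
u_{k-1}\lesssim\la_k(P_F)\lesssim\max(\la_k,\ \la_k/\la_{k+1}).
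\]
The implied constants here do not depend on $c_1$. We fix $c_1$ so large that
$\la_k/\la_{k+1}<1/\rho_k$ cannot account for this inequality. Then
$\la_k\gtrsim u_{k-1}\ge1/V$, and by \eqref{degF}
\begin{equation}\label{lam-tr}
\la\gtrsim V^{-2}.
\end{equation}

\subsection{Proof of Theorem~\ref{sesh}(i)}
By Lemma~\ref{curve} we may assume that $d\ge2$. If $F$ is transversal, then
$P_F\ge P|_{F'}$ is big and \eqref{lam-tr} holds.

Let $F$ be stable. Put $W=\pi(F)$ and $e=\dim W=k-1$. If $e=0$, then
$1=H\cdot F\lesssim\la V$. Let $e\ge1$. If $k\le d$, the linear systems in
Lemma~\ref{fib}(i) are spanned by semi-invariant sections, that is, by sections
of $jL$ with $j\le m$. So Lemma~\ref{sub} applies to $W\subset X$ and $L$, with
the same bound for the multiplicity. It also applies if $W=X$. We get a log
smooth pair $(W',\Theta_W,\bM)$ with big log divisor $P_W\preceq t_3L$, where
$t_3\lesssim1/\la$.

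The space $H^0(K_{F'}+\up{tH})$ has a basis of forms
$\sigma_iz^{j_i}\wedge\dlog z$, where the $\sigma_i$ are top forms on $W'$.
Along every divisorial valuation, the log order of such a form plus $t$ times
the multiplicity of $H$ is positive. Apply this to $H_0$, to $H$, and, for each
prime divisor $T\subset W'$, to the Gauss extension of $\mult_T$ that takes the
value $\mult_TL$ at $z$. We get
\[
0<j_i<t,\qquad \sigma_i\in H^0(K_{W'}+\up{j_iL}).
\]
Some $k+1$ of these forms define a generically finite map, of degree at most
$H'^k$. Each further form that enlarges the field at least halves the degree.
So $r\le k+1+\log_2H'^k$ of them define a birational map. By \eqref{Hprime},
$r^e\le e!\exp(r)\lesssim V^2$.

Put $O=\sum(1-1/m_T)T\le\Theta_W$, where $m_T=\den(\mult_TL)$. For the $r$
chosen forms put
\[
N_i=\dv\sigma_i+j_iL+O\ge0,\qquad\text{so that}\quad N_i\preceq(t_3+t)L .
\]
The field $\CC(W)=\CC(F)^{\Gm}$ is generated by the monomials
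$\prod\sigma_i^{n_i}$ with $\sum n_i=\sum n_ij_i=0$. The divisor of such a
monomial is $\sum n_iN_i$. Raise all components $T$ of the $N_i$ to multiplicity
$1$. This adds at most $\sum N_i$ to $P_W$, because
$1-\mult_T\Theta_W\le1/m_T\le\mult_T\sum N_i$. Lemma~\ref{units} applies to a log
resolution of the result, with reduced exceptional divisor. With \eqref{degF}
it gives
\[
1\lesssim(r/\la)^e\,L^e\cdot W=(r/\la)^e\,H^k\cdot F\lesssim\la V^3 .
\]

Thus $\la\gtrsim V^{-3}$ in all cases. By \eqref{square}, for an absolute
constant $c$ and $A\ge2$,
\[
\log_Q\frac1{\la_1(P)}\le cd^c+6\sum_{j=2}^d(d+1-j)A^{j-1}\le cd^c+24A^{d-1}.
\]
Since $c$ does not depend on $A$, we can choose $A$ so that the right-hand side
is at most $A^d$ for all $d$. \qed

\subsection{Proof of Theorem~\ref{sesh}(ii)}
Now (i) is known in all dimensions. Every component $E$ of $\down\Theta$, other
than those coming from $H_0$ and $H$ themselves, has $a(E)\ge\ep$. Put
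$P^+=P_F+(2k+1)H'$. This is the log divisor of a pair of type $(q,N)$, and it is
big by Lemma~\ref{pseff}. Let $E$ be a component of $\down\Theta$ not contained
in $\Bp(P^+)$. Lemma~\ref{reduced}(i), \eqref{degF}, \eqref{PF} and
\eqref{Hprime} give
\[
u_{k-1}^{k-1}\mult_EH\le\pos{(P^+)^{k-1}}\cdot H\lesssim\la V .
\]
So either $\la\gtrsim\ep u_d^d/V$, or $\mult_EH\le\ep/2$ for all such $E$.

Assume the latter, and put
\[
D=\sum_{E\subset\down\Theta}a(E)E-2(H-H_0)|_{F'}=D_+-D_- ,
\]
where $D_\pm\ge0$ have no common components. Then $D_-$ is supported in
$\Bp(P^+)$. The divisor $P^+-D\sim_\QQ(2k+1)H'+(2-1/q)L$ is nef. By (V2),
\[
D_-\le N_\sigma(P^++D_-)=N_\sigma\bigl((P^+-D)+D_+\bigr)\le D_+ .
\]
Hence $D\ge0$. If $F$ were stable, then $H$ would meet $F'$ in a divisor of log
discrepancy $0$, and $D$ would have multiplicity $-2$ there. So $F$ is
transversal, and $P_F\sim_\QQ D+(2-1/q)L$ is big. Thus \eqref{lam-tr} holds.

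In both cases $\la\ge\ep Q^{-cd^cA^d}$ for an absolute constant $c$. Now use
\eqref{square}. \qed

\section{Approximation and complements}\label{s-gap}
In this section all pairs are projective, of type $(q,N)$ and of dimension at
most $d$. We put
\[
\delta=\delta(d,Q)=Q^{-A_2^d},
\]
where the absolute constant $A_2\ge3$ is chosen so that
$2d\,\delta\,Q^{A^d}<1-\delta$.

\begin{lemma}\label{thr}
If $(X,B,\bM)$ is lc and $P$ is big, then $K_X+(1-\delta)(B+\bM_X)$ is big.
\end{lemma}
\begin{proof}
On a log smooth model this divisor is $(1-\delta)P+\delta K$. Apply
Theorem~\ref{sesh}(i) and Lemma~\ref{pseff}, and push forward.
\end{proof}

\begin{lemma}\label{local}
Let $X$ be $\QQ$-factorial and klt. If $(X,(1-\delta)B,(1-\delta)\bM)$ is lc,
then so is $(X,B,\bM)$.
\end{lemma}
\begin{proof}
We use induction on the dimension. If the claim fails, there is
$t\in[1-\delta,1)$ such that $(X,tB,t\bM)$ is lc but not klt. Lemma~\ref{plt},
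with $Z=X$, extracts an exceptional lc place $S\subset Y$ with $(Y,S)$ plt. By
Lemma~\ref{adj}, the pair $(Y,S+B_Y,\bM)$ induces a pair $(S,B_S,\bM_S)$ with the
same $Q$. The pair $(Y,S+tB_Y,t\bM)$ induces the lc pair
$(S,(1-t)\Diff_S(0)+tB_S,t\bM_S)$. By induction, applied to a small
$\QQ$-factorialization of $S$, the pair $(S,B_S,\bM_S)$ is lc.

Restrict to a general fibre of $S$ over its image in $X$. There $P_S$ is ample,
since $a(S,X,B,\bM)<0$ and $-S$ is ample over $X$. But
$K_S+t(B_S+\bM_S)\equiv-(1-t)\Diff_S(0)$ on this fibre. This contradicts
Lemma~\ref{thr}.
\end{proof}

\begin{proposition}\label{stab}
Let $X$ be $\QQ$-factorial and FT. Assume that there is an lc pair
$(X,\Delta,\bM')$, of arbitrary type, with $K_X+\Delta+\bM'_X\sim_\QQ0$,
$\Delta\ge(1-\delta)B$ and $\bM'-(1-\delta)\bM$ nef. Then $(X,B,\bM)$ has a
$\QQ$-complement.
\end{proposition}
\begin{proof}
Run a $-P$-MMP, ending with $X'$. It is crepant for $(X,\Delta,\bM')$. So
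$(X',(1-\delta)B',(1-\delta)\bM)$ is lc, and $(X',B',\bM)$ is lc by
Lemma~\ref{local}. Suppose that $X'$ has a fibration with $P'$ ample on the
fibres. On a general fibre, $K+(1-\delta)(B'+\bM)$ is big by Lemma~\ref{thr},
while its negative is pseudo-effective. This is impossible. So $-P'$ is nef,
hence semiample, and $(X',B',\bM)$ has a $\QQ$-complement. It pulls back to $X$
by the negativity lemma.
\end{proof}

\begin{corollary}\label{gap}
Let $(X,B,\bM)$ be lc with $X$ FT and $-P$ nef. If $a(E)<\delta$, then $E$ is an
lc place of some $\QQ$-complement. In particular, if $P\sim_\QQ0$, then every
log discrepancy is $0$ or at least $\delta$.
\end{corollary}
\begin{proof}
Extract $E$ on a $\QQ$-factorial FT model and give it multiplicity $1$. Apply
Proposition~\ref{stab}, taking for $(\Delta,\bM')$ the crepant pull-back of any
$\QQ$-complement.
\end{proof}

\section{The main theorem: Case $K+B\equiv0$}\label{s-zero}
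Put $e_0=1$ and $e_d=A_3^{2d-1}$ for $d\ge1$, where $A_3\ge6$ is a large
absolute constant.

\begin{theorem}\label{index}
Let $(X,B,\bM)$ be a projective lc pair of type $(q,N)$ and dimension $d$, with
$X$ FT and $P\sim_\QQ0$. Then $nP\sim0$ for some multiple $n$ of $q$ with
$n\le Q^{e_d}$.
\end{theorem}

The case $d=0$ is trivial. The induction uses the following form of adjunction
for fibre spaces.

\begin{lemma}[cf. {\cite[Prop.~6.3]{Bir}}]\label{base}
Assume Theorem~\ref{index} in dimension $k$. Let $(X,B,\bM)$ be a projective lc
pair of type $(q,N)$ with $X$ FT. Let $f\colon X\to Z$ be a contraction of
relative dimension $k$, with $\dim Z>0$ and $P\sim_\QQ0$ over $Z$. Then
\[
P=f^*P_Z+\tfrac1{q'}\dv g ,
\]
where $P_Z$ is the log divisor of an lc pair $(Z,B_Z,\bM_Z)$ of type $(q',N')$,
$q\mid q'$ and $2q'N'\le Q^{6e_k}$. The log discrepancy $a_Z(E)$ is the lc
threshold of the pull-back of $E$ over its generic point.
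\end{lemma}
\begin{proof}
For $k=0$ take the push-forward of the pair. Let $k\ge1$. There is a multiple
$q'\le Q^{e_k}$ of $q$ such that $q'P$ is principal on the generic fibre. This
gives $g$ and $P_Z$. Let $B_Z$ be the discriminant, and let $\bM_Z$ be the
b-divisor determined by $P_Z=K_Z+B_Z+\bM_Z$ on all models. It descends to a nef
divisor on some model by the canonical bundle formula for generalized pairs
\cite[Th.~1.4]{Fil}.

We check (b). Let $E$ be a prime divisor on $Z$. Let $E'\subset X$ dominate $E$
and have multiplicity $\mu$ in its pull-back. Then $m_E\mid\mu m_{E'}$ and
$a_Z(E)\le a(E')/\mu$. So $m_Ea_Z(E)\le1$.

We check (a). Let $E$ be a prime divisor on a smooth model $Z'$ of $Z$, and let
$X'\to Z'$ be a log resolution of $X$. Cutting $Z'$ by general hyperplanes, we
may assume that $Z'$ is a curve and $E$ is a point. Let $\sum\mu_jE_j$ be the
fibre, so that $a_Z(E)=\min a(E_j)/\mu_j$.

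Mix $(B,\bM)$ with a klt log Fano boundary, taken with a small weight $\eta$.
We get a klt boundary $\Gamma$ on $X$, big over $Z$, with
$K_X+\Gamma\sim_\QQ0$ over $Z$ and with log discrepancies on $X'$ within
$O(\eta)$ of the given ones. Let $0<\eta'\ll\eta$. Let $\Delta$ be the strict
transform of the horizontal part of $\Gamma$, plus $1-\eta'$ times the sum of
the $E_j$ and the horizontal exceptional divisors. Near $E$, the divisor
$K_{X'}+\Delta$ is $\QQ$-linearly equivalent over $Z'$ to an effective divisor.
Its components are the horizontal exceptional divisors and those $E_j$ for which
$(a(E_j,X,\Gamma)-\eta')/\mu_j$ is not minimal. The $(K_{X'}+\Delta)$-MMP over
$Z'$ contracts exactly these components.

The outcome $X''$ is FT over $Z'$. For small $\eta$, every surviving $E_j$ has
$a(E_j)=\mu_ja_Z(E)$. Hence $P''=P+a_Z(E)\sum\mu_jE_j$ is the log divisor of an
lc pair of type $(q,N)$ on $X''$, whose boundary contains the reduced fibre.
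Apply Lemma~\ref{plt} with $G$ the fibre, Theorem~\ref{index} to the resulting
$S$, and Remark~\ref{lift0}. We get $nP''\sim0$ near the fibre for some
$n\le6Q^{e_k}$. So $nq'(\mult_EP_Z+a_Z(E))\in\ZZ$. By \eqref{cong}, condition
(a) holds with $N'=6Q^{e_k}$. Finally $2q'N'\le12Q^{2e_k}\le Q^{6e_k}$.
\end{proof}

\subsection{Proof of Theorem~\ref{index}}
The assertion is invariant under crepant birational maps. We may assume that
$X$ is $\QQ$-factorial. Let $\delta=\delta(d,Q)$. By Corollary~\ref{gap}, the
finitely many divisors with $a(E,X,0)<\delta$ are lc places of the pair. Extract
them and run a $K$-MMP. So we may assume that $X$ is $\delta$-lc and is a Mori
fibre space over some $Z$.

Let $w=\dim Z>0$ and $k=d-w$. Lemma~\ref{base} and the inductive hypothesis on
$Z$ give $n\le Q^{6e_ke_w}\le Q^{e_d}$.

Now let $\rho(X)=1$. Suppose first that $(X,\frac\delta2G)$ is not klt for some
effective $G\sim_\QQ-K_X$. Let $c\le\delta/2$ be the lc threshold of $G$ with
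respect to $(X,(1-\delta)B,(1-\delta)\bM)$. The pair
$(X,(1-\delta)B+cG,(1-\delta)\bM)$ has anti-ample log divisor. Lemma~\ref{plt}
gives an lc place $S$ of it and a plt log Fano pair $(Y,\Gamma)$. By
Proposition~\ref{stab}, the pair on $Y$ obtained from $(B,\bM)$ by giving $S$
multiplicity $1$ has a $\QQ$-complement. Since $P\sim_\QQ0$, this means that $S$
is an lc place of $(X,B,\bM)$. The inductive hypothesis on $S$ and
Remark~\ref{lift0} give $n\le6Q^{e_{d-1}}\le Q^{e_d}$.

Suppose finally that $(X,\frac\delta2G)$ is klt for all such $G$. The
multiplicities of $B$ add up to at most $d+1$ \cite[18.24]{Utah}. So at most
$2d+2$ prime divisors on $X$ have $m_E\ge2$. Each of them has $m_E\le1/\delta$:
either $a(E)\ge\delta$, or $a(E)=0$ and $m_E=N_E\le N$. Hence $q_1P$ is integral
for a multiple $q_1\le q\delta^{-2d-2}$ of $q$. Let $\nu$ be the order of $q_1P$
in the class group. Let $\tilde X\to X$ be the corresponding cyclic cover, which
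is \'etale in codimension one. Then $\tilde X$ is a klt Fano variety. By
Theorem~\ref{sesh}(ii), applied to $(X,0,0)$, and by (M1),
\[
(-K_{\tilde X})^d=\nu(-K_X)^d\ge\nu\bigl(\delta^22^{-A_1^d}\bigr)^d .
\]

We claim that $(-K_{\tilde X})^d\le(2(d+1)/\delta)^d$. Otherwise the blowup of a
smooth point shows that the stability threshold of $\tilde X$ is less than
$\delta/2$. A stability threshold less than $1$ can be computed using
$\operatorname{Aut}(\tilde X)$-invariant divisors \cite[Th.~1.2]{Zhu}. So there
are a Galois invariant prime divisor $E$ over $\tilde X$ and an effective
$\tilde G\sim_\QQ-K_{\tilde X}$ with $\frac\delta2\mult_E\tilde G>a(E,\tilde X,0)$.
The Galois average of $\tilde G$ descends to $X$ and contradicts our assumption.

The claim bounds $\nu$. Thus $n=q_1\nu\le Q^{e_d}$, provided that $A_3$ is large
enough in terms of $A_1$ and $A_2$. \qed

\section{The main theorem: Case $-(K+B)$ is nef}
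\subsection{Proof of Theorem~\ref{main}}
We use induction on $d$, the case $d=0$ being trivial. Our pair has type
$(I,1)$, so $Q=2I$. By Proposition~\ref{reduction} we may assume $(*)$. If $Z'$
is a point, we apply Theorem~\ref{index}.

Let $w=\dim Z'>0$ and $k=d-w$. Lemma~\ref{base} gives a pair $(Z',B',\bM')$ of
type $(q',N')$, with $Q'=2q'N'\le Q^{6e_k}$ and
\[
K_X+B=f^*P'+\tfrac1{q'}\dv g .
\]
The variety $Z'$ is FT, and $-P'$ is ample.

For every effective $G\sim_\QQ-P'$, the pair $(Z',B'+G,\bM')$ is klt. Otherwise
replace $G$ by its multiple at the lc threshold plus a general member of
$|-P'|_\QQ$ with the remaining weight. The pull-back to $X$ is then a
$\QQ$-complement with an lc centre that does not dominate $Z'$, against $(*)$.
By Corollary~\ref{gap}, all log discrepancies of $(Z',B',\bM')$ are at least
$\delta(w,Q')$. By Theorem~\ref{sesh}(ii) there is a multiple $n$ of $q'$ with
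\[
n\,\la_1(-P')>w,\qquad n\le Q'^{\,A_4^w},
\]
for an absolute constant $A_4$.

Let $B_W$ be the crepant sub-boundary on a log resolution $W$ of $Z'$, and put
$D=\bM'_W-(n+1)P'$. By (M4) the divisor $K_W+\up D=\up{-nP'-B_W}$ has a nonzero
section $\varphi$. For a prime divisor $E$ on $Z'$, the number
$\mult_E(\dv\varphi-nP')$ lies in $\frac1{m_E}\ZZ$ and is greater than
$-a(E)\ge-1/m_E$. So $G=\frac1n\dv\varphi-P'$ is effective. Put
$B^+=B+f^*G$. Then
\[
n(K_X+B^+)=\dv\bigl(g^{n/q'}f^*\varphi\bigr).
\]
The pair $(X,B^+)$ is lc, because $(Z',B'+G,\bM')$ is klt. Also $I\mid n$.

Altogether, the bound $n_d$ in dimension $d$ satisfies
\[
n_d\le\max\Bigl(6n_{d-1},\ Q^{e_d},\ \max_{k+w=d}Q^{6e_kA_4^w}\Bigr),
\qquad n_0=I .
\]
Hence $n_d\le(2I)^{C^d}$ for an absolute constant $C$. Every constant used above
is effectively computable. \qed

\subsection{Proof of the corollaries}
Corollary~\ref{cor-zero} is immediate, since $B^+=B$ when $K_X+B\equiv0$. The
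upper bound in Corollary~\ref{cor-sharp} is Theorem~\ref{main}. For the lower
bound we use the familiar Sylvester-type example. Put $t_1=I$ and
$t_{i+1}=t_i(t_i+1)$. On $\PP^d$ take general hyperplanes $H_0,\dots,H_{d+1}$ and
\[
B=\frac1IH_0+\sum_{i=1}^d\Bigl(1-\frac1{t_i+1}\Bigr)H_i
+\Bigl(1-\frac1{t_{d+1}}\Bigr)H_{d+1}.
\]
Since $1/t_i=1/(t_i+1)+1/t_{i+1}$, we have $K+B\equiv0$. The pair is lc, and it
is klt for $I\ge2$. Every $n$-complement with $I\mid n$ is monotonic
\cite[Lemma~3.5]{PS09}, so it equals $B$. Therefore $t_{d+1}\mid n$. Finally
$t_{d+1}\ge t_2^{2^{d-1}}\ge(2I)^{2^{d-1}}$. \qed

\begin{thebibliography}{ELMNP}
\bibitem[Amb]{Amb} F. Ambro, \emph{The adjunction conjecture and its
applications}, arXiv:math/9903060.
\bibitem[AI]{AI} F. Ambro, A. Ito, \emph{Successive minima of line bundles},
Adv. Math. 365 (2020).
\bibitem[Bir]{Bir} C. Birkar, \emph{Anti-pluricanonical systems on Fano
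varieties}, Ann. of Math. 190 (2019).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan,
\emph{Existence of minimal models for varieties of log general type}, J. Amer.
Math. Soc. 23 (2010).
\bibitem[BZ]{BZ} C. Birkar, D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations
and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES 123 (2016).
\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell,
\emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of
negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{Differentiability of
volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).
\bibitem[Cas]{Cas} J. W. S. Cassels, \emph{An introduction to the geometry of
numbers}, Springer, 1959.
\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of
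ample line bundles}, J. Differential Geom. 42 (1995).
\bibitem[ELMNP]{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye,
M. Popa, \emph{Restricted volumes and base loci of linear series}, Amer. J.
Math. 131 (2009).
\bibitem[FFMP]{FFMP} F. Figueroa, S. Filipazzi, J. Moraga, J. Peng,
\emph{Complements and coregularity of Fano varieties}, Forum Math. Sigma 13
(2025), e39.
\bibitem[Fil]{Fil} S. Filipazzi, \emph{On a generalized canonical bundle formula
and generalized adjunction}, Ann. Sc. Norm. Super. Pisa 21 (2020).
\bibitem[Fuj]{Fuj} O. Fujino, \emph{Notes on the weak positivity theorems}, Adv.
Stud. Pure Math. 74 (2017).
\bibitem[FH]{FH} O. Fujino, K. Hashizume, \emph{Adjunction and inversion of
adjunction}, Nagoya Math. J. 249 (2023).
\bibitem[FKL]{FKL} M. Fulger, J. Koll\'ar, B. Lehmann, \emph{Volume and Hilbert
function of $\mathbb R$-divisors}, Michigan Math. J. 65 (2016).
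\bibitem[HMX]{HMX} C. Hacon, J. McKernan, C. Xu, \emph{ACC for log canonical
thresholds}, Ann. of Math. 180 (2014).
\bibitem[HLS]{HLS} J. Han, J. Liu, V. V. Shokurov, \emph{ACC for minimal log
discrepancies of exceptional singularities}, arXiv:1904.12642.
\bibitem[HK]{HK} J.-M. Hwang, J. Keum, \emph{Seshadri-exceptional foliations},
Math. Ann. 325 (2003).
\bibitem[Jet]{Jet} \emph{Jet estimates and canonical non-vanishing -- A survey},
arXiv:2612.21064.
\bibitem[Kwk]{Kwk} M. Kawakita, \emph{Inversion of adjunction on log
canonicity}, Invent. Math. 167 (2007).
\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{Subadjunction of log canonical divisors,
II}, Amer. J. Math. 120 (1998).
\bibitem[Utah]{Utah} J. Koll\'ar et al., \emph{Flips and abundance for algebraic
threefolds}, Ast\'erisque 211 (1992).
\bibitem[MM]{MM} Y. Miyaoka, S. Mori, \emph{A numerical criterion for
uniruledness}, Ann. of Math. 124 (1986).
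\bibitem[Nak]{Nak} M. Nakamaye, \emph{Seshadri constants and the geometry of
surfaces}, J. Reine Angew. Math. 564 (2003).
\bibitem[OAI]{OAI} OpenAI, \emph{Bounded klt complements for Fano contractions},
preprint, 2026, github.com/openai/math.
\bibitem[PS01]{PS01} Yu. G. Prokhorov, V. V. Shokurov, \emph{The first main
theorem on complements: from global to local}, Izv. Math. 65 (2001).
\bibitem[PS09]{PS09} Yu. G. Prokhorov, V. V. Shokurov, \emph{Towards the second
main theorem on complements}, J. Algebraic Geom. 18 (2009).
\bibitem[Sho00]{Sho00} V. V. Shokurov, \emph{Complements on surfaces}, J. Math.
Sci. 102 (2000).
\bibitem[Sho20]{Sho20} V. V. Shokurov, \emph{Existence and boundedness of
$n$-complements}, arXiv:2012.06495.
\bibitem[TW]{TW} B. Totaro, C. Wang, \emph{Klt varieties of general type with
small volume}, arXiv:2104.12200.
\bibitem[Zhu]{Zhu} Z. Zhuang, \emph{Optimal destabilizing centers and
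equivariant K-stability}, Invent. Math. 226 (2021).
\end{thebibliography}
\end{document}
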